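\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\hBP}[1]{\widehat{BP}\langle #1\rangle}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P^\infty}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\wedge}
\newcommand{\sur}{/\!\!/}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}

\title{On the Tate spectra of $\tmf$ and $\BP{n}$ at all primes}
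\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P42, 55N22, 55N34, 55T15}
\keywords{Tate spectrum}

\begin{document}

\begin{abstract}
The Tate construction is expected to lower chromatic height by one. Bailey and Ricka gave an instance of this by splitting the $C_2$-Tate spectrum of $\tmf$ into suspensions of $\ko$. We extend their theorem to every prime, and we prove its analogue for truncated Brown--Peterson spectra at every height: the $C_p$-Tate spectrum of $\BP{n}$ is a product of suspensions of the $p$-completion of $\BP{n-1}$. The latter was conjectured in 1986 by Davis, Johnson, Klippenstein, Mahowald and Wegmann. We also show that from height two onward these splittings cannot be multiplicative.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a prime $p$. For a spectrum $X$, write $\widehat X$ for its $p$-completion and $t(X)=X^{tC_p}$ for the Tate spectrum \cite{GM95} of the trivial $C_p$-action. When $p=2$,
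\begin{equation}\label{eq:mahowald}
t(X)\simeq \Sigma\varprojlim_k\,(P_{-k}\sm X),
\end{equation}
where $P_{-k}$ is the stunted real projective spectrum with cells in dimensions $\geq -k$. Lin's theorem \cite{Lin80} identifies $t(S^0)$ with the completed sphere, and the resulting filtration of the stable stems defines the root invariant. Root invariants tend to raise chromatic height \cite{MS88}. Correspondingly, $t$ is expected to turn a theory of height $n$ into copies of a theory of height $n-1$. The results closest to ours are the following.

\begin{description}
\item[1984] Davis and Mahowald \cite{DM84} split $t(\ko)$ at $p=2$ into integral Eilenberg--Mac\,Lane spectra.
\item[1986] Davis, Johnson, Klippenstein, Mahowald and Wegmann \cite{DJKMW} split the Tate spectrum of $\BP2$ into suspensions of $\hBP1$. They conjecture the corresponding statement for all $\BP n$.
\item[1998] Ando, Morava and Sadofsky \cite{AMS98} split a completion of $t(E(n))$ into copies of $E(n-1)$. Their splitting becomes multiplicative after a base extension.
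\item[2007] Hill \cite{Hill} computes the homotopy groups of $\tmf^{t\Sigma_3}$.
\item[2019] Bailey and Ricka \cite{BR} split $t(\tmf)$ at $p=2$ into suspensions of $\ko$. Li, Lorman and Quigley \cite{LLQ} extend the theorem of Ando, Morava and Sadofsky to Real Johnson--Wilson theories.
\end{description}

The results on this list that hold at every height concern periodic theories and require a $K(n-1)$-localization. To our knowledge, the conjecture of 1986 has remained open for every $n\geq3$. We prove two splitting theorems. The first removes the restriction on the prime from the theorem of Bailey and Ricka.

\begin{thm}\label{thm:tmf}
For every prime $p$, the spectrum $t(\tmf)$ is a product of suspensions of $\widehat{\ko}$, with $p^2-1$ factors in any $24$ consecutive degrees. Explicitly,
\[
t(\tmf)\simeq
\begin{cases}
\prod_{j\in\ZZ}\Sigma^{8j}\,\widehat\ko & p=2,\\[2pt]
\prod_{j\in\ZZ}\Sigma^{6j}\,(\widehat\ko\vee\Sigma^2\widehat\ko) & p=3,\\[2pt]
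\prod_{j\in\ZZ}\Sigma^{2j}\,\widehat\ko^{\,\vee (p^2-1)/12} & p\geq5.
\end{cases}
\]
\end{thm}

The second, which is our main result, settles the conjecture.

\begin{thm}\label{thm:bpn}
For every prime $p$ and every $n\geq1$ there are equivalences of spectra
\[
t(\BP n)\simeq\prod_{j\in\ZZ}\Sigma^{2j}\hBP{n-1},\qquad
(\BP n^{t\Sigma_p})^\wedge_p\simeq\prod_{j\in\ZZ}\Sigma^{2(p-1)j}\hBP{n-1}.
\]
On the left, $\BP n$ may be replaced by any form of it in the sense of Definition~\ref{defn:form}.
\end{thm}

We deduce Theorem~\ref{thm:tmf} from Theorem~\ref{thm:bpn}. Its case $p=2$ is the theorem of \cite{BR}, for which we give an independent proof (see Remark~\ref{rem:BR}). Its case $p\geq5$ can also be obtained by combining \cite{DJKMW} with Lee's splitting of $\tmf$ \cite{Lee}.

The functor $t$ is lax symmetric monoidal, so one can ask whether these equivalences respect products. An equivalence of ring spectra $t(\tmf)\simeq\ko[x^{\pm1}]$ is asserted in \cite[Theorem 1.2]{BR}. Our last theorem shows that there is none.

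\begin{thm}\label{thm:ring}
Let $p$ be any prime. There is no map of homotopy ring spectra $\ko\to t(\tmf)$, and for $n\geq2$ there is no map of homotopy ring spectra $\BP{n-1}\to t(\BP n)$.
\end{thm}

The main step towards Theorem~\ref{thm:bpn} is to construct a map $\BP{n-1}\to t(\BP n)$ that preserves the unit. We show that any finite number of $v_n,v_{n+1},\dots$ can be made to vanish by a change of coordinate over a finite free extension of $\pi_0t(\BP n)$. Projecting from the extension back to the base loses the product but keeps the unit.

Several ingredients come from elsewhere. Extending scalars to compare formal groups is an idea of \cite{AMS98}. Our first change of coordinate is Lubin's isogeny \cite{Lub67}, in its guise as a power operation \cite{Qui71,And95}. Our estimates give $v_i$ a weight close to $p^i$, a variant of the Brown--Gitler weight used in the work of Angeltveit--Lind \cite{AL} and Lee \cite{Lee} on the uniqueness of $\BP n$. Adjoining $p$-power roots of a system of parameters is a device familiar from the direct summand conjecture.

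\section{Some particular formal group laws}\label{sec:fgl}

Let $v_1,v_2,\ldots\in BP_*\subset MU_{(p)*}$ be the Hazewinkel generators. Put $v_0=p$, $t_0=1$ and $I=(v_0,v_1,\dots)$. Recall that $BP_*BP=BP_*[t_1,t_2,\dots]$ classifies strict isomorphisms of $p$-typical formal group laws, and that
\begin{equation}\label{eq:modI2}
\eta_R(v_j)\equiv\sum_{i=0}^j v_i\,t_{j-i}^{p^i},\qquad
[p](x)\equiv\sum_{i\geq0}v_ix^{p^i}\pmod{I^2}.
\end{equation}
Indeed, by Hazewinkel's recursion the coefficients $\ell_i$ of the logarithm have nonnegative $I$-adic valuation, and $p\ell_i-v_i$ has valuation at least $2$. Now use $\eta_R(\ell_j)=\sum\ell_it_{j-i}^{p^i}$ and $[p](x)=\exp(p\log x)$; see \cite[Appendix A2]{Rav}.

In this section $(A,\mm)$ is a complete Noetherian local ring with residue field $\FF_p$. The \emph{parameters} of a $p$-typical law over $A$ are the images $w_0=p,w_1,w_2,\dots$ of the $v_j$.

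\begin{defn}\label{defn:controlled}
Let $m\geq0$. A $p$-typical law over $A$ is \emph{$m$-controlled} if $w_0,\dots,w_m\in\mm$ and, for every $N>m$, there is a real number $\eps\geq0$ with
\begin{equation}\label{eq:eps}
\sum_{k=1}^Np^{-k}+\eps\,(m+1)\,p^{-m-1}\leq1
\end{equation}
such that each $w_j$ with $m<j\leq N$ lies in the ideal generated by the monomials $w_0^{e_0}\cdots w_m^{e_m}$ with $\sum e_i(p^i+\eps)>p^j+\eps$.
\end{defn}

We will remove the higher parameters of such a law, beginning with the linearized problem. Fix $m$, $N$ and $\eps$ satisfying \eqref{eq:eps}. Let
\[
\widetilde Q=\ZZ[z_0^{1/p^\infty},\dots,z_m^{1/p^\infty}],\qquad Q=\widetilde Q/p,
\]
graded by giving $z_i$ the \emph{weight} $p^i+\eps$.

\begin{lem}\label{lem:linear}
Let $m<j\leq N$ and let $\mu\in Q$ be a monomial of weight at least $p^j+\eps$. There are homogeneous $\tau_1,\dots,\tau_N\in Q$, with $\tau_k$ of weight at least $p^k-1$, such that for $m<l\leq N$
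\[
\sum_{i=0}^m z_i\,\tau_{l-i}^{p^i}=
\begin{cases}\mu& l=j,\\ 0& l\neq j.\end{cases}
\]
\end{lem}

\begin{proof}
Choose $r\geq N$ so that $\mu^{1/p^j}$ lies in the polynomial ring $Q_r=\FF_p[z_0^{1/p^r},\dots,z_m^{1/p^r}]$. Let $U_1$ be the free $Q_r$-module on generators $f_k$ of weight $p^{-k}$, for $1\leq k\leq N$. Let $U_0$ be free on generators $e_l$ of weight $-\eps p^{-l}$, for $m<l\leq N$. The map
\[
\phi\colon U_1\to U_0,\qquad \phi(f_k)=\sum_{\substack{m<l\leq N\\ 0\leq l-k\leq m}}z_{l-k}^{1/p^l}\,e_l,
\]
preserves weight. Let $C$ be its cokernel.

At a geometric point of $\operatorname{Spec}Q_r$ other than the origin, let $h$ be the least index with $z_h\neq0$. The columns $k=l-h$, for $m<l\leq N$, form a triangular matrix with nonzero diagonal at that point. So $C$ has finite length, and the ideal of maximal minors of $\phi$ has grade $m+1=\operatorname{rk}U_1-\operatorname{rk}U_0+1$. Under this condition the Buchsbaum--Rim complex is a free resolution of $C$ of length $m+1$ \cite[Theorem A2.10]{Eis}. Its last term is $U_1$ if $m=0$, and otherwise it is
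\[
\textstyle\bigwedge^NU_1\otimes\bigwedge^{N-m}U_0^*\otimes(\operatorname{Sym}^{m-1}U_0)^*.
\]
Since $\sum_{l>m}p^{-l}\leq2p^{-m-1}$, the generators of the last term have weight at most the left side of \eqref{eq:eps}. Thus $\operatorname{Tor}^{Q_r}_{m+1}(C,\FF_p)$ lies in weights at most $1$. By the Koszul complex, this Tor group is the socle of $C$ shifted up by the sum of the weights of the variables. Hence $C$ vanishes in weights $\geq1$.

The element $\mu^{1/p^j}e_j$ has some weight $d\geq1$. It therefore equals $\phi(\sum\theta_kf_k)$ with $\theta_k$ of weight $d-p^{-k}$. Put $\tau_k=\theta_k^{p^k}$ and raise the coefficient of $e_l$ in this equation to the power $p^l$.
\end{proof}

\begin{prop}\label{prop:normal}
Let $G$ be an $m$-controlled law over $A$ and let $N>m$. There is a nonzero finite free $A$-algebra
\[
S=A[[y_1,\dots,y_q]]/(f_1,\dots,f_q),
\]
with $f_1,\dots,f_q$ a regular sequence, over which $G$ is strictly isomorphic to a $p$-typical law whose parameters of index $m+1,\dots,N$ are zero.
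\end{prop}

\begin{proof}
Let $g_j\in A[t_1,\dots,t_j]$ be the image of $\eta_R(v_j)$. We must solve the equations $g_{m+1}=\dots=g_N=0$ in an algebra $S$ of the stated kind.

Take $\eps$ as in Definition~\ref{defn:controlled}. Let
\[
A_r=A[z_0^{1/p^r},\dots,z_m^{1/p^r}]/(z_0-w_0,\dots,z_m-w_m),\qquad A_\infty=\bigcup_rA_r.
\]
These rings are local. Let $\mathfrak n$ be the maximal ideal of $A_\infty$, and let $\cF^a\subset A_\infty$ be the ideal generated by the images of the monomials of $\widetilde Q$ of weight at least $a$. Write $a_j=p^j+\eps$. Then $p\in\cF^{1+\eps}$, and by hypothesis there is a number $0<\delta\leq1$ with $w_j\in\cF^{a_j+\delta}$ for $m<j\leq N$.

Suppose $t_k\in\cF^{p^k-1}A'$ for $1\leq k\leq N$, where $A'$ is any $A_\infty$-algebra. Consider a monomial of degree $2(p^l-1)$ in the $v_i$ and $t_k$ that contains at least two factors $v_i$, counting $v_0$. Its value lies in $\cF^{p^l-1+2(1+\eps)}A'\subset\cF^{a_l+\delta}A'$. The terms $w_it_{l-i}^{p^i}$ with $m<i\leq l$ also lie in $\cF^{a_l+\delta}A'$. So \eqref{eq:modI2} gives
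\begin{equation}\label{eq:linearize}
g_l(t)\equiv\sum_{i=0}^mz_i\,t_{l-i}^{p^i}\pmod{\cF^{a_l+\delta}A'},\qquad m<l\leq N.
\end{equation}

Choose $r$ with $p^{-r}(a_0+\dots+a_m)<\delta$. Let $M_l$ be the finite set of monomials in the $z_i^{1/p^r}$ whose weight lies in $[a_l,a_l+\delta)$. Every monomial of $\widetilde Q$ of weight at least $a_l+\delta$ is a proper multiple of an element of $M_l$. To see this, round its exponents down to $p^{-r}\ZZ$, which loses less than $\delta$ in weight, and then remove factors $z_i^{1/p^r}$ one at a time. Hence
\begin{equation}\label{eq:round}
\cF^{a_l+\delta}\subset\sum_{\mu\in M_l}\mu\,\mathfrak n.
\end{equation}

For each pair $\alpha=(j,\mu)$ with $m<j\leq N$ and $\mu\in M_j$, introduce a variable $s_\alpha$ of weight zero. Let $\tau_k^\alpha\in\widetilde Q$ be homogeneous lifts of the elements given by Lemma~\ref{lem:linear}, and substitute
\[
t_k=\sum_\alpha\tau_k^\alpha\,s_\alpha^{p^k}\qquad(1\leq k\leq N).
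\]
In $\widetilde Q[s]$, the difference $\sum_{i=0}^m z_it_{l-i}^{p^i}-\sum_{\mu\in M_l}\mu\,s_{l,\mu}^{p^l}$ is divisible by $p$, and all its terms have weight at least $a_l$. Its image therefore lies in $\cF^{a_l+\delta}A_\infty[s]$. By \eqref{eq:linearize} and \eqref{eq:round} we can write
\[
g_l(t)=\sum_{\mu\in M_l}\mu\,h_{l,\mu},\qquad h_{l,\mu}\equiv s_{l,\mu}^{p^l}\pmod{\mathfrak n},
\]
for certain polynomials $h_{l,\mu}\in A_\infty[s]$. All of this is defined over some $A_{r'}$. The equations $g_l=0$ are then solved in $S=A_{r'}[[s]]/(h_\alpha)$.

Since $A_{r'}=A[[y_0,\dots,y_m]]/(y_i^{p^{r'}}-w_i)$, the ring $S$ is a power series ring over $A$ modulo as many equations as there are variables. The ring $S/\mm S$ is nonzero and finite, because $h_{l,\mu}$ reduces to $s_{l,\mu}^{p^l}$ over the residue field of $A_{r'}$. So the equations form a regular sequence modulo $\mm$. It follows that they form a regular sequence and that $S$ is flat over $A$ \cite[Corollary to Theorem 22.5]{Mats}. By completeness $S$ is finite over $A$, hence free.
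\end{proof}

We now turn to the laws carried by Tate spectra. Let $n\geq1$ and $E_*=\ZZ_{(p)}[v_1,\dots,v_n]$. Let $F$ be the law classified by any graded ring map $BP_*\to E_*$ that fixes $v_1,\dots,v_n$. Give $x$ degree $-2$, and put $u_j=v_jx^{p^j-1}$ and $\langle p\rangle(x)=[p](x)/x$. The degree zero part of $E_*((x))/[p](x)$ is
\begin{equation}\label{eq:A}
A=\ZZ_{(p)}[[u_1,\dots,u_n]]/\langle p\rangle(x).
\end{equation}
The series $\langle p\rangle(x)$ has constant term $p$. By \eqref{eq:modI2} it is congruent to $p+u_1+\dots+u_n$ modulo $(p,u_1,\dots,u_n)^2$. So $A$ is a complete regular local ring of dimension $n$, with
\begin{equation}\label{eq:max}
\mm=(u_1,\dots,u_n)=(p,u_1,\dots,u_{n-1}).
\end{equation}
It carries the law $G(y,z)=x^{-1}F(xy,xz)$, whose parameters are the $u_j$.

\begin{prop}\label{prop:controlled}
Over the ring \eqref{eq:A}, the law $G$ is isomorphic to an $(n-1)$-controlled law.
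\end{prop}

\begin{proof}
The total $C_p$-power operation of $MU$, reduced modulo the transfer, gives a ring map $\Psi\colon MU_{(p)*}\to E_*[[x]]/\langle p\rangle(x)$ with the following properties \cite{Qui71,And95}. It multiplies degrees by $p$, it satisfies $\Psi(a)\equiv a^p$ modulo $x$, and
\[
\psi(y)=\prod_{i=0}^{p-1}\bigl(y+_F[i](x)\bigr)
\]
is a homomorphism from $F$ to the law classified by $\Psi$.

The linear coefficient of $x^{-p}\psi(xy)$ is a unit of $A$. So $G$ is isomorphic over $A$ to the law classified by the map sending $a\in MU_{2d}$ to $x^{pd}\Psi(a)$. Let $G'$ be the $p$-typification of this law. Its parameters are $w_0=p$ and $w_j=x^{p(p^j-1)}\Psi(v_j)$. The ideal $(v_0,\dots,v_{n-1})$ is invariant, so by \eqref{eq:max} the elements $w_0,\dots,w_{n-1}$ generate $\mm$.

Define two decreasing filtrations of $A$ by ideals generated by monomials:
\[
\cF_u^a=\Bigl(u_1^{e_1}\cdots u_n^{e_n}:\sum e_ip^{i-1}\geq a\Bigr),\qquad
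\cF_w^a=\Bigl(w_0^{e_0}\cdots w_{n-1}^{e_{n-1}}:\sum e_ip^i\geq a\Bigr).
\]
If $\sum e_i(p^i-1)=d>0$, then $\sum e_ip^{i-1}\geq(d+1)/p$. Thus
\begin{equation}\label{eq:degree}
x^dE_{2d}\subset\cF_u^{(d+1)/p}\qquad(d>0).
\end{equation}
We claim that $w_j\in\cF_u^{p^j}$ for all $j$. For $j=0$ this is \eqref{eq:max}. Let $j\geq1$. Since $E_*$ is concentrated in degrees divisible by $2(p-1)$, the difference $\Psi(v_j)-v_j^p$ is divisible by $x^{p-1}$. So $w_j-u_j^p$ is a convergent sum of elements of $x^dE_{2d}$ with
\[
d\geq p(p^j-1)+p-1=p^{j+1}-1.
\]
By \eqref{eq:degree} this sum lies in $\cF_u^{p^j}$, and also $u_j\in\cF_u^{p^{j-1}}$. The claim follows. In particular $\cF_w^a\subset\cF_u^a$.

Next we show that the two filtrations agree. For $0\leq i<n$, the claim gives
\[
w_i\equiv c_iu_{i+1}+\pi_i(u_1,\dots,u_i)\pmod{\cF_u^{p^i+1}},
\]
where $c_i\in\ZZ$ and $\pi_i$ is an integer combination of monomials with $\sum e_kp^{k-1}=p^i$. The matrix expressing the basis $w_0,\dots,w_{n-1}$ of $\mm/\mm^2$ in terms of the basis $u_1,\dots,u_n$ is triangular with diagonal entries $c_i$. So each $c_i$ is a unit, and induction on $i$ gives $u_{i+1}\in\cF_w^{p^i}+\cF_u^{p^i+1}$. Hence $\cF_u^a\subset\cF_w^a+\cF_u^{a+1}$ for every integer $a$. Iterating gives $\cF_u^a=\cF_w^a$, because $\cF_w^a$ contains a power of $\mm$.

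We have shown that $w_j\in\cF_w^{p^j}$. For $j\geq n$, each monomial generating $\cF_w^{p^j}$ has at least two factors, so it satisfies $\sum e_i(p^i+\eps)>p^j+\eps$ for every $\eps>0$. For fixed $N$ we have $\sum_{k=1}^Np^{-k}<1$, so \eqref{eq:eps} holds for small $\eps>0$. Thus $G'$ is $(n-1)$-controlled.
\end{proof}

\section{The Tate spectrum of $\BP n$}\label{sec:bpn}

Call a map of spectra \emph{unital} if it is compatible up to homotopy with the given maps from $S^0$. Theorem~\ref{thm:bpn} is proved in two steps. Lemma~\ref{lem:realize} turns Proposition~\ref{prop:normal} into a unital map out of $\BP m$, and Lemma~\ref{lem:recognize} shows that any such map yields a splitting.

We use the following fact about quotients. If $\Lambda$ is an $E_\infty$-ring with homotopy in even degrees and $a\in\pi_*\Lambda$ is not a zero divisor, then $\Lambda/a$ admits the structure of an $E_1$-$\Lambda$-algebra \cite[\S3]{Ang08}. We take $\BP m$ to be the quotient of $MU_{(p)}$ by the $v_j$ with $j>m$, together with polynomial generators in the degrees other than $2(p^j-1)$, chosen in the kernel of Quillen's idempotent. It is an $E_1$-$MU_{(p)}$-algebra.

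\begin{defn}\label{defn:form}
Let $\Lambda^0$ be a connective $p$-local $E_\infty$-ring whose homotopy is an evenly graded domain, with a $p$-typical orientation. A \emph{form of $\BP n$} is an $E_1$-$\Lambda^0$-algebra $E$ such that $\pi_*\Lambda^0\to E_*$ is surjective and $\ZZ_{(p)}[v_1,\dots,v_n]\to E_*$ is bijective.
\end{defn}

With $\Lambda^0=MU_{(p)}$, this includes $BP/(v'_{n+1},v'_{n+2},\dots)$ for every choice of generators $v_j'$. With $\Lambda^0=E$, it includes $\tmf_1(3)_{(2)}$ as a form of $\BP2$ \cite{LN14}.

For $X$ bounded below we have, by \cite[Lemmas I.2.6 and I.2.9]{NS18},
\begin{equation}\label{eq:postnikov}
t(X)\simeq\varprojlim_i t(\tau_{\leq i}X),\qquad t(X)\simeq t(\widehat X).
\end{equation}
The Tate spectrum of an Eilenberg--Mac\,Lane spectrum is an $H\ZZ$-module whose homotopy is killed by $p$. Hence $t(X)$ is $H\FF_p$-local.

\begin{lem}\label{lem:local}
Let $B$ be a connective spectrum, and let $V$ be a finite spectrum with nonzero mod $p$ homology such that $\pi_*(B\sm V)$ is a finite $p$-group. Let $(d_\alpha)$ be a family of integers taking each value finitely often. If $R$ is $H\FF_p$-local and a map $\bigvee_\alpha\Sigma^{d_\alpha}B\to R$ becomes an equivalence after smashing with $V$, then $R\simeq\prod_\alpha\Sigma^{d_\alpha}\widehat B$.
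\end{lem}

\begin{proof}
By the finiteness hypotheses, $\bigvee\Sigma^{d_\alpha}B\to\prod\Sigma^{d_\alpha}\widehat B$ is also a $V$-equivalence. Its target is $H\FF_p$-local. Every $V$-acyclic spectrum is $H\FF_p$-acyclic, so both $R$ and the product are $V$-local. Both are therefore the $V$-localization of the wedge.
\end{proof}

\begin{lem}\label{lem:realize}
Let $\Lambda$ be a $p$-local $E_\infty$-ring with $\Lambda_*=\Lambda_0[x^{\pm1}]$, where $\Lambda_0$ is a domain and $|x|=-2$. Let $R$ be an $E_1$-$\Lambda$-algebra such that $\Lambda_*\to R_*$ is surjective and $R_0$ is a complete Noetherian local ring with residue field $\FF_p$. If the formal group law of $R$ is isomorphic over $R_0$ to an $m$-controlled law, then there is a unital map $\BP m\to R$.
\end{lem}

\begin{proof}
Fix $N>m$ and take $S=R_0[[y_1,\dots,y_q]]/(f_1,\dots,f_q)$ from Proposition~\ref{prop:normal}. Over $S$, the law of $R$ is isomorphic to a $p$-typical law $G''$ with $v_{m+1}=\dots=v_N=0$. Rescaling the coordinate of $G''$ preserves these properties, so we may take the isomorphism to be strict.

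Put $Z=(\CP)^q$ and
\[
\Lambda'=F(Z_+,\Lambda)\sm MU,\qquad R'=F(Z_+,R)\sm MU.
\]
Then $\Lambda'$ is an $E_\infty$-algebra over $MU_{(p)}$ through the right factor, and $R'$ is an $E_1$-$\Lambda'$-algebra. Both are even and $2$-periodic. The map between them on $\pi_0$ is the surjection
\[
\Lambda_0[[y_1,\dots,y_q]][b_1,b_2,\dots]\to R_0[[y_1,\dots,y_q]][b_1,b_2,\dots],
\]
where the $b_k$ are the coefficients of the universal strict isomorphism. Our isomorphism defines a surjection $\pi_0R'\to S$. Its kernel is generated by a regular sequence $f_1,\dots,f_q,b_1-\beta_1,b_2-\beta_2,\dots$ with $\beta_k\in R_0[[y_1,\dots,y_q]]$. Lift this sequence to elements $a_1,a_2,\dots$ of the domain $\pi_0\Lambda'$, and form the $E_1$-$\Lambda'$-algebra
\[
X=R'\sm_{\Lambda'}\Lambda'/a_1\sm_{\Lambda'}\Lambda'/a_2\sm_{\Lambda'}\cdots.
\]
Then $X_*=S[x^{\pm1}]$, and $MU_{(p)*}\to X_*$ classifies $G''$, made homogeneous using $x$. The homotopy of the left $R$-module $X$ is free on a finite basis containing $1$. So $X$ is a wedge of copies of $R$, and there is a unital map $X\to R$.

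Let $c\in MU_{(p)*}$ be one of the generators killed in $\BP m$, of degree at most $2(p^N-1)$. It vanishes in $X_*$. Since $X$ is an $MU_{(p)}$-algebra, multiplication by $c$ on $X$ is null as a module map. Thus every $MU_{(p)}$-module map $M\to X$ extends over $M/c$. Starting from the unit, we obtain a unital map $B_N\to X\to R$, where $B_N$ is the quotient of $MU_{(p)}$ by these finitely many generators.

The connectivity of $B_N\to\BP m$ tends to infinity with $N$. Choose a $p$-local cell structure of finite type on $\BP m$, with skeleta $B^{(k)}$. We have shown that the set of unital classes in $R^0(B^{(k)})$ is nonempty for every $k$. It is a closed subset of a finitely generated $R_0$-module, so it is compact Hausdorff. The inverse limit of these sets is therefore nonempty. By the Milnor sequence, any element of it lifts to $R^0(\BP m)$.
\end{proof}

\begin{lem}\label{lem:recognize}
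Let $R$ be an $H\FF_p$-local ring spectrum with $R_*$ even and commutative, and with a ring map $BP\to R$. Suppose that $p,v_1,\dots,v_m$ is a regular sequence in $R_*$, and that the quotient is finite in each degree, with a homogeneous basis in degrees $d_\alpha$. If there is a unital map $f\colon\BP m\to R$, then $R\simeq\prod_\alpha\Sigma^{d_\alpha}\hBP m$.
\end{lem}

\begin{proof}
Write $J=(v_0,\dots,v_m)$ and lift the basis to elements $e_\alpha\in R_*$. The products $e_\alpha\cdot f$ define a map
\[
\Phi\colon W=\bigvee_\alpha\Sigma^{d_\alpha}\BP m\to R.
\]
The composite $BP\sm BP\to R\sm\BP m\xrightarrow{1\sm f}R\sm R\to R$ induces a left $BP_*$-linear map $\lambda\colon BP_*BP\to R_*$ with $\lambda(1)=1$ and $\lambda(\eta_R(a))=f_*(a)$. Recall that $\eta_R(v_i)\equiv v_i$ modulo $(v_0,\dots,v_{i-1})$. So for $v^e=v_0^{e_0}\cdots v_m^{e_m}$, the difference $f_*(v^e)-v^e$ is an $R_*$-linear combination of monomials $v^{e'}$ with $\sum e_i'=\sum e_i$ and $\sum ie_i'<\sum ie_i$. Thus $\Phi_*$ preserves the $J$-adic filtrations, and on associated graded groups it is unitriangular with respect to the bases $e_\alpha v^e$. In particular, $\pi_*W\to R_*/J^k$ is surjective for every $k$.

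By the periodicity theorem \cite{HS98} there is a generalized Moore spectrum $V$ with $BP_*V=BP_*/J'$, where $J'=(v_0^{i_0},\dots,v_m^{i_m})$. By regularity, the bottom cell of $V$ induces isomorphisms $\pi_*W/J'\cong\pi_*(W\sm V)$ and $R_*/J'\cong\pi_*(R\sm V)$. These groups have the same finite order in each degree. The map between them is surjective, since $J'$ contains a power of $J$. So $\Phi\sm V$ is an equivalence, and Lemma~\ref{lem:local} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bpn}]
Let $E$ be a form of $\BP n$ over $\Lambda^0$, and put $\Lambda=F(\CP_+,\Lambda^0)[x^{-1}]$. Then $R=t(E)=F(BC_{p+},E)[x^{-1}]$ is an $E_1$-$\Lambda$-algebra, and $R_*=E_*((x))/[p](x)$ \cite{GM95,AMS98}. This is a quotient of $\Lambda_*=\Lambda^0_*((x))$, and $R_0$ is the ring \eqref{eq:A}. Proposition~\ref{prop:controlled} and Lemma~\ref{lem:realize} give a unital map
\begin{equation}\label{eq:unital}
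\BP{n-1}\to t(E).
\end{equation}
By \eqref{eq:max}, the sequence $p,v_1,\dots,v_{n-1}$ is regular in $R_*$ with quotient $\FF_p[x^{\pm1}]$. Lemma~\ref{lem:recognize} gives the first equivalence.

The $p$-completion of $E^{t\Sigma_p}$ is the summand of $t(E)$ whose homotopy consists of the $\FF_p^\times$-invariants. As the law is $p$-typical, $\FF_p^\times$ acts on $x$ through the Teichm\"uller character. The invariants are therefore the homotopy groups in degrees divisible by $2(p-1)$. So the product of the factors $\Sigma^{2(p-1)j}\hBP{n-1}$ maps to this summand by an equivalence.
\end{proof}

\section{The Tate spectrum of $\tmf$}\label{sec:tmf}

Write $T=t(\tmf)$. We compare $T$ with $t(E)$, where $E$ is the following $E_\infty$-$\tmf$-algebra:
\[
\begin{array}{llll}
p=2: & E=\tmf_1(3)_{(2)}, & E_*=\ZZ_{(2)}[a_1,a_3], & |a_i|=2i,\\[2pt]
p=3: & E=\tmf_1(2)^\wedge_3, & E_*=\ZZ_3[a_2,a_4], & |a_i|=2i,\\[2pt]
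p\geq5: & E=\tmf^\wedge_p, & E_*=\ZZ_p[c_4,c_6], & |c_i|=2i.
\end{array}
\]
In each case $E_*/(p,v_1,v_2)$ is finite, because a Weierstrass curve without a cusp has height at most two. For $p=2,3$ there is a finite complex $Y$, with even cells and a single bottom cell $S^0$, and a unital $p$-adic equivalence $\tmf\sm Y\to E$ \cite{Mat16}. For $p=3$ it is $Y=S^0\cup e^4\cup e^8$, with $P^1P^1$ nonzero on $H^0Y$.

We treat the odd primes in Lemmas~\ref{lem:elliptic} and~\ref{lem:three}, and the prime $2$ in Lemmas~\ref{lem:ass}--\ref{lem:ko}. The first lemma is known. It is due to Lee \cite{Lee} for $p\geq5$, and is attributed to Hopkins and Mahowald in \cite{Hill} for $p=3$. It also follows quickly from Section~\ref{sec:bpn}.

\begin{lem}\label{lem:elliptic}
For odd $p$, the spectrum $E$ is a finite wedge of even suspensions of $\hBP2$. There are two summands if $p=3$, and $(p-1)(p^2-1)/24$ if $p\geq5$.
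\end{lem}

\begin{proof}
The ring $E_*$ is free over $\ZZ_p[v_1,v_2]$. Comparing Poincar\'e series shows that its rank is the stated number, and that its generators lie in degrees less than $2(p-1)(p+2)$. So for $j\geq3$, the element $v_j$ is an $E_*$-linear combination of monomials $v_1^av_2^b$ with
\[
d:=(p-1)a+(p^2-1)b>p^j-1-(p-1)(p+2)\geq(p-1)(p^2-1).
\]
This forces $a+b\geq p$. Taking $\eps=p+1$, we get
\[
a(p+\eps)+b(p^2+\eps)=d+(a+b)(p+2)>p^j+\eps.
\]
Also \eqref{eq:eps} holds for $m=2$, since $1/(p-1)+3(p+1)/p^3<1$. So the law of $R=F(\CP_+,E)[x^{-1}]$ is $2$-controlled. Here $R_0$ is a power series ring in two variables over $\ZZ_p$. Lemma~\ref{lem:realize}, with $\Lambda=R$, gives a unital map $\BP2\to R$.

The cofiber of $x\colon\Sigma^{-2}F(\CP_+,E)\to R$ is a free $E$-module on $1,x^{-1},x^{-2},\dots$, so there is a unital map $R\to E$. Now apply Lemma~\ref{lem:recognize} to $E$.
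\end{proof}

\begin{lem}\label{lem:three}
For $p=3$ there is an equivalence $T\simeq\prod_{j\in\ZZ}\Sigma^{6j}(\hBP1\vee\Sigma^2\hBP1)$.
\end{lem}

\begin{proof}
For $k=2,5$, compose the class $x^k\in E^{2k}(BC_3)$ with the projection of $Y$ onto its top cell. This gives a class $\gamma_k\in\widehat{\tmf}{}^{2k+8}(BC_3)$. Since $H^4(\tmf;\FF_3)=0$, the operation $P^1$ kills the unit class of $\tmf$. So the image of $\gamma_k$ in $H^*(BC_3;\FF_3)$ is
\[
\pm P^1P^1x^k=\pm k(k+2)x^{k+4}\neq0.
\]
Thus $\gamma_k$ acts invertibly on the Tate spectrum of each Postnikov layer of $\widehat{\tmf}$. By \eqref{eq:postnikov} it is a unit in $T_*$. We obtain units in degrees $-12$ and $-18$, so $T$ is $6$-periodic.

By construction these units lie in the image of the $T_*$-linear map $\pi_*t(E)=\pi_*(T\sm Y)\to\pi_*\Sigma^8T$. This map is therefore surjective, and $T_*$ is even. Consequently $T$ is complex orientable and
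\[
t(E)\simeq T\sm Y\simeq T\vee\Sigma^4T\vee\Sigma^8T.
\]
Applying $t$ to the unital map $\BP2\to E$ from Lemma~\ref{lem:elliptic} and using \eqref{eq:unital}, we get a unital map $\BP1\to t(\BP2)\to t(E)\to T$.

Let $V(0)$ and $V(1)$ be the Smith--Toda complexes. By Lemma~\ref{lem:elliptic} and Theorem~\ref{thm:bpn}, the spectra $t(E)\sm V(0)$ and $t(E)\sm V(1)$ have even homotopy, and the second has dimension two in each even degree. It follows that $3,v_1$ is a regular sequence in $T_*$. The numbers $d_j=\dim\pi_{2j}(T\sm V(1))$ satisfy $d_j+d_{j-2}+d_{j-4}=2$ and $d_{j+3}=d_j$. Hence $d_0+d_1+d_2=2$.

We have $\pi_*(E\sm V(1))=\FF_3[a_4]$. The class $1$ comes from $\tmf\sm V(1)$, and so does $a_4$. Indeed $Y/S^0\simeq\Sigma^4C\alpha_1$ and $C\alpha_1$ is the $7$-skeleton of $Y$, so the obstruction to lifting $a_4$ lies in
\[
\pi_4(\tmf\sm C\alpha_1\sm V(1))=\pi_4(E\sm V(1))=0.
\]
Modulo $(3,v_1)$ the series $[3](x)$ is divisible by $x^9$, so its coefficients are divisible by $a_4^2$. Thus $1$ and $a_4$ are nonzero in $\pi_*(t(E)\sm V(1))=\FF_3[a_4]((x))/[3](x)$, and their lifts have nonzero image in $\pi_*(T\sm V(1))$. So $d_0\geq1$ and $d_1=d_4\geq1$, which forces $(d_0,d_1,d_2)=(1,1,0)$. Lemma~\ref{lem:recognize} finishes the proof.
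\end{proof}

\begin{rem}
Since $T_*\subset\pi_*t(E)$, the $\FF_3^\times$-invariants of $T_*$ are the groups in degrees divisible by $4$. Hence
\[
(\tmf^{t\Sigma_3})^\wedge_3\simeq\prod_{j\in\ZZ}\Sigma^{12j}\bigl(\hBP1\vee\Sigma^8\hBP1\bigr).
\]
In \S7 of the arXiv version of \cite{Hill}, Hill conjectures that there is no splitting with a single $\BP1$ every twelve degrees. Smashing the equivalence above with $V(1)$ confirms this.
\end{rem}

Now let $p=2$, and let $H^*$ denote mod $2$ cohomology. Recall that $H^*\tmf=\SA\sur\SA(2)$ \cite{Mat16} and $H^*\ko=\SA\sur\SA(1)$. We call $t-s$ the \emph{stem} of the bidegree $(s,t)$.

\begin{lem}\label{lem:ass}
For a bounded below spectrum $K$ of finite type, there is a natural strongly convergent spectral sequence
\[
E_2^{s,t}(K)=\prod_{j\in\ZZ}\Ext_{\SA(1)}^{s,t-8j}(\FF_2,H^*K)\Longrightarrow[\Sigma^{t-s}K,T].
\]
\end{lem}

\begin{proof}
By \eqref{eq:mahowald}, the $2$-complete spectrum $F(K,T)$ is the limit of the tower $\Sigma\tmf\sm P_{-k}\sm DK^{(k)}$. For a tower of bounded below spectra of finite type, there is an Adams spectral sequence which starts from $\Ext_\SA$ of the colimit of the cohomologies and converges strongly to the homotopy of the completed limit \cite[Proposition 2.2]{LNR12}. Here its $E_2$-term is $\Ext_{\SA(2)}(\Sigma P\otimes M,\FF_2)$, where $P=\varinjlim H^*P_{-k}$ and $M$ is the graded dual of $H^*K$.

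Let $F_l\subset P$ be the $\SA(2)$-submodule generated by the classes of degree less than $l$. Lin, Davis, Mahowald and Adams \cite{LDMA} give an isomorphism of $\SA$-modules
\[
\SA\otimes_{\SA(2)}P/F_l\cong\bigoplus_{8j-1\geq l}\Sigma^{8j-1}\SA\sur\SA(1).
\]
Since $M$ is bounded above, the top degree of $F_l\otimes M$ tends to $-\infty$ with $l$. So in a fixed bidegree, $\Ext_{\SA(2)}(F_l\otimes M,\FF_2)$ vanishes for $l\ll0$. Likewise $\Ext_{\SA(1)}(\Sigma^{8j}M,\FF_2)$ vanishes there for $j\ll0$. Change of rings gives the stated $E_2$-term.
\end{proof}

Write $\tExt$ for Tate cohomology over $\SA(1)$. It agrees with $\Ext$ for $s>0$. For $s=0$ it is the group of maps modulo those that factor through a free module.

\begin{lem}\label{lem:vanish}
The group $\tExt^{s,t}(\FF_2,\SA\sur\SA(1))$ is zero whenever $t-s\equiv6\pmod 8$.
\end{lem}

\begin{proof}
Let $L=\SA(1)/\SA(1)(Sq^1,Sq^2Sq^3)$, and let $\Omega$ be the syzygy functor. By Mahowald's splitting \cite{Mah81} (see also \cite[\S2]{BOSS}), up to free summands $\SA\sur\SA(1)$ is a direct sum of $\SA(1)$-modules $\Sigma^{8a}(\Sigma^{-1}\Omega)^bM$ with $M=\FF_2$ or $M=\Sigma^4L$. The functor $\Sigma^{-1}\Omega$ does not change stems. So it suffices to treat these two modules $M$.

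The dual of $\Sigma^4L$ is $\Sigma^{-7}\SA(1)/\SA(1)Sq^2$. The groups $\Ext_{\SA(1)}(-,\FF_2)$ of $\FF_2$, of $\Sigma^4L$ and of this dual are the Adams $E_2$-terms of $\ko$, $\tau_{\geq4}\ko$ and $\Sigma^{-8}\tau_{\geq1}\ko$ respectively. All three are concentrated in stems $0,1,2,4$ modulo $8$.

For $s\geq0$, the group $\tExt^{s,t}(\FF_2,M)$ is a quotient of $\Ext^{s,t}_{\SA(1)}(M^*,\FF_2)$, so it vanishes. For $s<0$, Tate duality identifies it with the dual of $\tExt^{-1-s,-6-t}(M,\FF_2)$. This group has nonnegative cohomological degree and stem $-5-(t-s)\equiv5\pmod8$, so it vanishes too.
\end{proof}

\begin{rem}\label{rem:BR}
The argument in \cite[\S3]{BR} uses the vanishing of $\Ext^{s,t}_{\SA(1)}(\FF_2,\SA\sur\SA(1))$ for $s>0$ and $t-s\equiv3\pmod4$. This fails in negative stems. For instance, the summand $\Sigma^8(\Sigma^{-1}\Omega)^3\FF_2$ contributes $\tExt^{-1,-6}(\FF_2,\FF_2)=\FF_2$ at $s=2$, $t-s=-13$. For this reason we do not quote the case $p=2$ of Theorem~\ref{thm:tmf}. In the next lemma, the map \eqref{eq:unital} moves the obstruction from stem $-1$ to stem $-2$.
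\end{rem}

Fix a finite spectrum $V$ whose cohomology is free over $\SA(1)$ on one generator of degree zero \cite{DM81}. Then $\ko\sm V\simeq H\FF_2$.

\begin{lem}\label{lem:ko}
There is a unital map $\ko\to T$.
\end{lem}

\begin{proof}
Let $K$ be the cofiber of $S^0\to\ko$. We must show that the composite $o\colon\Sigma^{-1}K\to S^0\to T$ is null.

Lemma~\ref{lem:ass}, applied to the dual of $C\eta$, shows that $T\sm C\eta$ has even homotopy. So $S^0\to T\sm C\eta$ extends over $Y$, and then $T$-linearly over $T\sm Y\simeq t(E)$. As $E$ is a form of $\BP2$, the map \eqref{eq:unital} gives a unital composite
\[
\ko\to\ku_{(2)}\simeq\BP1\to t(E)\to T\sm C\eta.
\]
Thus $o$ becomes null in $T\sm C\eta$, and $o=\eta\,o'$ for some $o'\in[\Sigma^{-2}K,T]$.

Consider the map $K\to K\sm V$ given by the bottom cell. In cohomology it is a surjection from a free, hence injective, $\SA(1)$-module. So $E_2(K\sm V)$ is concentrated on the line $s=0$. This spectral sequence collapses, and $\eta$ acts as zero on its abutment because $\eta$ raises filtration. Now $H^*K$ is an $\SA(1)$-summand of $\SA\sur\SA(1)$. By Lemma~\ref{lem:vanish}, in stem $-2$ the term $E_2(K)$ vanishes for $s>0$, and $E_2(K\sm V)\to E_2(K)$ is surjective for $s=0$. Therefore $o'$ extends over $\Sigma^{-2}K\sm V$, and $o=\eta\,o'=0$.
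\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tmf}]
For odd $p$ there is the Adams splitting $\widehat\ko\simeq\bigvee_{i=0}^{(p-3)/2}\Sigma^{4i}\hBP1$. So the case $p=3$ is Lemma~\ref{lem:three}. For $p\geq5$, Lemma~\ref{lem:elliptic} and Theorem~\ref{thm:bpn} express $T$ as a product with $(p-1)(p^2-1)/24$ factors $\hBP1$ in each even degree. The product in the statement has the same factors.

Let $p=2$, and take a unital map $f\colon\ko\to T$ from Lemma~\ref{lem:ko}. The term $E_2(S^0)$ vanishes in stems $7$ modulo $8$. So the generator of $E_2^{0,8j}(S^0)$ survives and detects a class $e_j\in\pi_{8j}T$. The term $E_2(DV)$ consists of one copy of $\FF_2$ in each bidegree $(0,8j)$, and the bottom cell of $V$ maps $E_2(S^0)$ onto it. Hence the images of the $e_j$ form a basis of $\pi_*(T\sm V)$. It follows that the map $\bigvee_j\Sigma^{8j}\ko\to T$ with components $e_j\cdot f$ is an equivalence after smashing with $V$. Lemma~\ref{lem:local} completes the proof.
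\end{proof}

\section{The ring structure}\label{sec:ring}

Let $E$ be either $\BP n$ with $n\geq2$, or one of the rings of Section~\ref{sec:tmf}, in which case we put $n=2$. Then $E_*$ is a polynomial ring on $n$ generators, and it is finite over the subalgebra generated by $v_1,\dots,v_n$. Moreover $v_j\in(v_1,\dots,v_n)^2$ for $j>n$, for degree reasons (see the proof of Lemma~\ref{lem:elliptic}).

Let $R=t(E)$, and let $G$ be its law over $R_0$, with parameters $u_j=v_jx^{p^j-1}$. The complete local ring $R_0/(u_0,\dots,u_{n-2})$ has positive dimension, since it is the quotient of a regular local ring of dimension $n+1$ by $n$ elements. Choose a quotient of it that is a one-dimensional domain, and let $\cO$ be its normalization. This is a complete discrete valuation ring of characteristic $p$. Let $K$ be its fraction field.

The ideal $(u_{n-1},u_n)\subset\cO$ is nonzero and proper. By \eqref{eq:modI2} we have $u_{n-1}+u_n\in(u_{n-1},u_n)^2$. So $u_{n-1}$ and $u_n$ have the same finite positive valuation, and $G_K$ has height $n-1$. The following lemma is in the spirit of Igusa's theorem on monodromy around a supersingular point.

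\begin{lem}\label{lem:nonconstant}
There is no finite extension $L$ of $K$ over which $G$ is isomorphic to a formal group law defined over $\FF_p$.
\end{lem}

\begin{proof}
Suppose $G_L\cong H_L$ with $H$ defined over $\FF_p$. Then $H$ has height $n-1\geq1$. Enlarge $L$ so that $u_n=\lambda^{p^n-1}$ for some $\lambda\in L$. Consider the ring map $E_*\to L$ that sends $a\in E_{2d}$ to $ax^d\lambda^{-d}$. It sends $v_0,\dots,v_{n-2}$ to zero, $v_{n-1}$ into the maximal ideal of $\cO_L$, and $v_n$ to $1$. By integrality it lands in $\cO_L$. So $G_L$ is isomorphic to the generic fiber of a law $\Gamma$ over $\cO_L$ whose special fiber has height $n$.

The $p$-divisible group of $H_L$ is then the identity component of the generic fiber of $\Gamma[p^\infty]$. By de Jong's theorem \cite[Corollary 1.2]{dJ98}, homomorphisms between the generic fibers of $p$-divisible groups over $\cO_L$ extend uniquely over $\cO_L$. We obtain a nonzero homomorphism $H[p^\infty]_{\cO_L}\to\Gamma[p^\infty]$. It vanishes on the special fiber, where it is a map between one-dimensional formal groups of different heights. But reduction to the special fiber is injective on homomorphisms of $p$-divisible groups over $\cO_L$. This is a contradiction.
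\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Suppose $\BP{n-1}\to R=t(\BP n)$ is a ring map. The given orientation of $R$ factors through $MU_{(p)}$, over which $R$ is an algebra. So it combines with the new orientation $BP\to\BP{n-1}\to R$ to give a ring map $BP_*BP\to R_*$. Thus $G$ is isomorphic to a $p$-typical law with $v_j=0$ for all $j\geq n$. Over $K$ this law has height $n-1$, so $v_{n-1}$ is its only nonzero parameter. After adjoining a root of $v_{n-1}$ and rescaling, it is defined over $\FF_p$. This contradicts Lemma~\ref{lem:nonconstant}.

Now suppose $\ko\to t(\tmf)$ is a ring map, and take $E$ as in Section~\ref{sec:tmf}. Composing with $t(\tmf)\to R=t(E)$ gives a map of $R_*$-algebras $R_*\ko\to R_*$. We have $\ku\simeq\ko\sm C\eta$ as $\ko$-modules, and $\eta=0$ in $R_*$. So $R_*\ku$ is free over $R_*\ko$ on generators of degrees $0$ and $2$. The degree zero part $C$ of $R_*\ku\otimes_{R_*\ko}R_*$ is therefore a commutative $R_0$-algebra that is free of rank two. Over $C$, the law $G$ is isomorphic to the law of $\ku$, which has the form $y+z+\beta yz$.

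Let $L$ be a residue field of $C\otimes_{R_0}K$. Since $G_L$ has height one, $\beta\neq0$ in $L$. So $G_L$ is isomorphic to the multiplicative law, which again contradicts Lemma~\ref{lem:nonconstant}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And95} M. Ando, \emph{Isogenies of formal group laws and power operations in the cohomology theories $E_n$}, Duke Math. J. 79 (1995).

\bibitem{AMS98} M. Ando, J. Morava and H. Sadofsky, \emph{Completions of $\mathbf Z/(p)$-Tate cohomology of periodic spectra}, Geom. Topol. 2 (1998), 145--174.

\bibitem{Ang08} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).

\bibitem{AL} V. Angeltveit and J. A. Lind, \emph{Uniqueness of $BP\langle n\rangle$}, J. Homotopy Relat. Struct. 12 (2017).

\bibitem{BR} S. M. Bailey and N. Ricka, \emph{On the Tate spectrum of tmf at the prime 2}, Math. Z. 291 (2019). References are to the version arXiv:0904.3687.

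\bibitem{BOSS} M. Behrens, K. Ormsby, N. Stapleton and V. Stojanoska, \emph{On the ring of cooperations for 2-primary topological modular forms}, J. Topol. 12 (2019).

\bibitem{DJKMW} D. M. Davis, D. C. Johnson, J. Klippenstein, M. Mahowald and S. Wegmann, \emph{The spectrum $(P\wedge BP\langle2\rangle)_{-\infty}$}, Trans. Amer. Math. Soc. 296 (1986), 95--110.

\bibitem{DM81} D. M. Davis and M. Mahowald, \emph{$v_1$- and $v_2$-periodicity in stable homotopy theory}, Amer. J. Math. 103 (1981).

\bibitem{DM84} D. M. Davis and M. Mahowald, \emph{The spectrum $(P\wedge bo)_{-\infty}$}, Math. Proc. Cambridge Philos. Soc. 96 (1984).

\bibitem{Eis} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem{GM95} J. P. C. Greenlees and J. P. May, \emph{Generalized Tate cohomology}, Mem. Amer. Math. Soc. 113 (1995).

\bibitem{Hill} M. A. Hill, \emph{The 3-local tmf-homology of $B\Sigma_3$}, Proc. Amer. Math. Soc. 135 (2007); arXiv:math/0511649.

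\bibitem{HS98} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem{dJ98} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).

\bibitem{LN14} T. Lawson and N. Naumann, \emph{Strictly commutative realizations of diagrams over the Steenrod algebra and topological modular forms at the prime 2}, Int. Math. Res. Not. (2014).

\bibitem{Lee} D. J. Lee, \emph{Uniqueness of $p$-local truncated Brown--Peterson spectra}, arXiv:2405.00889.

\bibitem{LLQ} G. Li, V. Lorman and J. D. Quigley, \emph{Tate blueshift and vanishing for Real oriented cohomology}, arXiv:1910.06191.

\bibitem{Lin80} W. H. Lin, \emph{On conjectures of Mahowald, Segal and Sullivan}, Math. Proc. Cambridge Philos. Soc. 87 (1980).

\bibitem{LDMA} W. H. Lin, D. M. Davis, M. E. Mahowald and J. F. Adams, \emph{Calculation of Lin's Ext groups}, Math. Proc. Cambridge Philos. Soc. 87 (1980).

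\bibitem{Lub67} J. Lubin, \emph{Finite subgroups and isogenies of one-parameter formal Lie groups}, Ann. of Math. 85 (1967).

\bibitem{LNR12} S. Lun{\o}e-Nielsen and J. Rognes, \emph{The topological Singer construction}, Doc. Math. 17 (2012).

\bibitem{Mah81} M. Mahowald, \emph{bo-resolutions}, Pacific J. Math. 92 (1981).

\bibitem{MS88} M. Mahowald and P. Shick, \emph{Root invariants and periodicity in stable homotopy theory}, Bull. London Math. Soc. 20 (1988).

\bibitem{Mat16} A. Mathew, \emph{The homology of tmf}, Homology Homotopy Appl. 18 (2016).

\bibitem{Mats} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{NS18} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{Qui71} D. Quillen, \emph{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. 7 (1971).

\bibitem{Rav} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

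\end{thebibliography}

\end{document}
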